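\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rmd}{\,\mathrm{d}}

\begin{document}

\title[Zero speed for Brownian polymers and self-interacting walks]{Zero speed for Brownian polymers and self-interacting random walks in dimensions two and higher}
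\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider processes whose drift is created by their own past: the Brownian polymers of Durrett and Rogers, and a general class of self-interacting random walks on $\Z^d$. The interaction may have any strength and sign, provided that it decays like a power of the distance with exponent larger than $3/2$. The process starts with an empty past. We prove a strong law of large numbers in every dimension, and show that the velocity has at most two nonzero values, which point in opposite directions. If $d\ge2$ and the interaction is invariant under rotations or under the symmetries of the lattice, then the speed is zero and a linear displacement is exponentially unlikely. This establishes, for radial interactions in every dimension $d\ge2$, the analogue of the zero-speed conjecture of Durrett and Rogers. It also shows that the ``true'' self-avoiding walk is sub-ballistic for $d\ge2$. For walks, the decay exponent cannot be lowered.
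\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Description of the model and main results}

Let $B$ be a standard Brownian motion in $\R^d$ and let $f:\R^d\to\R^d$ be Lipschitz. The \textbf{Brownian polymer} of Durrett and Rogers \cite{DR} is the unique solution of
\begin{equation}\label{eq:polymer}
X_t=B_t+\int_0^tb_s\rmd s,\qquad b_s:=\int_0^sf(X_s-X_u)\rmd u .
\end{equation}
Its lattice counterpart is a \textbf{self-interacting random walk}. This is a nearest-neighbor process $(S_n)_{n\ge0}$ on $\Z^d$ with $S_0=0$ and
\begin{equation}\label{eq:walk}
\P(S_{n+1}-S_n=u\mid S_0,\dots,S_n)=p(S_0,\dots,S_n;u),
\end{equation}
where the \emph{rule} $p$ is unchanged when the whole path is translated. We write $X_t$ also for the linear interpolation of the walk. The symbols $\|\cdot\|$, $\langle\cdot,\cdot\rangle$ and $|\cdot|$ stand for the Euclidean norm, the scalar product and, applied to a set of times, Lebesgue measure.

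The first question about such a process is whether its past can sustain a drift. Our starting point is the work of Ngoc and Nguyen \cite{NN1,NN2}, following Menshikov and Volkov \cite{MV}, in which the self-interaction is replaced by a prescribed drift of size $\|S_n\|^\alpha/n^\beta$. The answer is then governed by the critical line $2\beta=1+\alpha$. Above this line the drift leaves no trace in the scaling limit, and below it the drift drives the walk away superdiffusively. A detailed analysis is also possible when the past acts only through its barycenter \cite{CMVW}. In \eqref{eq:polymer} and \eqref{eq:walk} the past has no finite-dimensional summary, and much less is known.

Durrett and Rogers proved that $\limsup\|X_t\|/t<\infty$ when $f$ has compact support. For $d=1$ they conjectured that $X_t/t\to0$ when $f$ is odd, repulsive and of short range; see also \cite[Conjecture~1]{TTV}. Strong laws for \eqref{eq:polymer} have been obtained in dimension one for nonnegative $f$ \cite{DR,CM}, and for odd $f$ with a non-integrable tail, in which case the polymer is superballistic \cite{MT}. Tarr\`es, T\'oth and Valk\'o \cite{TTV} proved zero speed for $d=1$ when $-f$ is the derivative of a smooth integrable function of positive type and the empty past is replaced by a stationary Gaussian environment. The results in higher dimensions \cite{HTV,TV,CG} rest on the same kind of invariant measure. To our knowledge no law of large numbers was available for the polymer \eqref{eq:polymer} itself when $d\ge2$, even for a smooth, radial, compactly supported repulsion.

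We work under one of the following two assumptions.

\begin{assumption}\label{as:polymer}
The process is the polymer \eqref{eq:polymer}, and $\|f(x)\|\le C(1+\|x\|)^{-1-\beta}$ for some $C<\infty$ and $\beta>1/2$.
\end{assumption}

Call a finite sequence of points \emph{$M$-sparse at $x$} if, for every $r\ge1$, at most $Mr$ of its terms are within distance $r$ of $x$.

\begin{assumption}\label{as:walk}
The process is the walk \eqref{eq:walk}. There is $\beta>1/2$, and for each $M$ there are positive constants $\eps_M,\rho_M,C_M$, such that the following hold for all paths $(\omega_0,\dots,\omega_n)$ and all steps $u$.
\begin{itemize}
\item[(i)] If $(\omega_0,\dots,\omega_n)$ is $M$-sparse at $\omega_n$, then $p(\omega_0,\dots,\omega_n;u)\ge\eps_M$.
\item[(ii)] If an initial segment $(\omega_0,\dots,\omega_m)$ is $M$-sparse at $\omega_n$ and lies at distance at least $\rho\ge\rho_M$ from $\omega_n$, then
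\[
\bigl|\log p(\omega_0,\dots,\omega_n;u)-\log p(\omega_m,\dots,\omega_n;u)\bigr|\le C_M\rho^{-\beta}.
\]
\end{itemize}
\end{assumption}

Assumption~\ref{as:walk} holds whenever $p$ is a strictly positive function of the numbers of visits to the sites, and of traversals of the directed edges, within a fixed distance of the walker. Indeed, $M$-sparse paths show only finitely many local configurations, and the left side in (ii) vanishes for large $\rho$. This covers the \emph{true self-avoiding walk} of Amit, Parisi and Peliti \cite{APP}, for which
\[
p(\omega_0,\dots,\omega_n;u)\ \propto\ \exp\bigl(-g\,\#\{k\le n:\omega_k=\omega_n+u\}\bigr),\qquad g>0 .
\]
It also covers its bond version, and edge-, vertex- and once-reinforced walks with arbitrary positive weights. By \eqref{eq:dyadic} below, the assumption holds as well for the rule $p\propto\exp\langle u,\sum_kf(\omega_n-\omega_k)\rangle$ with $f$ bounded as in Assumption~\ref{as:polymer}. Uniform ellipticity is not required.

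Let
\[
\cV:=\{v\in\R^d\setminus\{0\}:\ \P(X_t/t\to v)>0\}.
\]

\begin{theorem}\label{thm:LLN}
Let $d\ge1$, and suppose that Assumption~\ref{as:polymer} or Assumption~\ref{as:walk} holds.
\begin{itemize}
\item[a.] \textbf{Law of large numbers:} Almost surely, $X_t/t$ converges to an element of $\cV\cup\{0\}$.
\item[b.] \textbf{Possible velocities:} The set $\cV$ has at most two elements. If it has two, they point in opposite directions.
\item[c.] \textbf{Exponential bound:} Let $e$ be a unit vector with $\langle e,v\rangle\le0$ for all $v\in\cV$. For each $\eps>0$ there is $c>0$ such that $\P(\max_{s\le t}\langle e,X_s\rangle\ge\eps t)\le \mathrm e^{-ct}$ for all large $t$.
\end{itemize}
\end{theorem}

Our main result follows from this description.

\begin{theorem}\label{thm:zero}
Let $d\ge2$, and suppose that Assumption~\ref{as:polymer} or Assumption~\ref{as:walk} holds. Let $G$ be a group of orthogonal matrices that leaves no line invariant. Suppose that, for all $R\in G$, we have $f(Rx)=Rf(x)$ in the first case and $p(R\omega;Ru)=p(\omega;u)$ in the second. Then $X_t/t\to0$ almost surely. Moreover, for each $\eps>0$ there is $c>0$ such that
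\[
\P\Bigl(\max_{s\le t}\|X_s\|\ge\eps t\Bigr)\le \mathrm e^{-ct}\quad\text{for all large }t.
\]
\end{theorem}

One may take for $G$ the group of rotations or the group of signed permutation matrices. Thus every radial kernel $f(x)=g(\|x\|)x$ satisfying Assumption~\ref{as:polymer} has zero speed when $d\ge2$. This is the multidimensional analogue of the conjecture of Durrett and Rogers, with no condition on the sign, size or Fourier transform of the kernel. It includes the regularized Coulomb force $x/(1+\|x\|^3)$ in $\R^3$. Likewise, the true self-avoiding walk on $\Z^d$, $d\ge2$, started from zero local time, is sub-ballistic for every $g$. The corresponding statement for the uniform self-avoiding walk is a theorem of Duminil-Copin and Hammond \cite{DH}.

The condition $\beta>1/2$ comes from the critical line. If the process escapes at a linear rate, then $n$ units of time later its old past exerts a drift of order $n^{-\beta}$. This is a spatio-temporal drift with $\alpha=0$, and it lies above the critical line exactly when $\beta>1/2$. For walks, the restrictions on $d$ and $\beta$ in Theorem~\ref{thm:zero} are needed.

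\begin{theorem}\label{thm:sharp}
\leavevmode
\begin{itemize}
\item[a.] \textbf{Dimension one:} There is a reflection-invariant rule on $\Z$ which satisfies Assumption~\ref{as:walk} and has $\cV=\{-1/3,1/3\}$.
\item[b.] \textbf{Below the critical exponent:} Let $d\ge2$ and $0<\beta<1/2$. There is a rule $p\ge1/(4d)$, invariant under all signed permutations and satisfying conditions \textup{(i)} and \textup{(ii)} of Assumption~\ref{as:walk} with this $\beta$, for which $S_n/n$ does not converge to $0$ in probability.
\end{itemize}
\end{theorem}

We do not settle the original one-dimensional conjecture. For odd $f$, Theorem~\ref{thm:LLN} gives only that $\cV$ is empty or of the form $\{v,-v\}$, and Theorem~\ref{thm:sharp}(a) shows that symmetry and locality alone cannot exclude the second case on the line. We also do not know whether the exponent is optimal within the class of polymers \eqref{eq:polymer}.

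\subsection{Structure of the paper and strategies of proofs}

Theorems~\ref{thm:LLN} and~\ref{thm:zero} are proved in Section~\ref{sec:main}, for both models at once. There are three obstacles. The drift has no a priori bound, an interaction of infinite range is never forgotten exactly, and no invariant measure is known in this generality. We proceed as follows.
\begin{itemize}
\item Suppose that the past is thin and lies behind a hyperplane, and that the future moves away from this hyperplane. Then the drift produced by the past is square integrable in time, so the law of the future is comparable to that of a new process with an empty past (Lemma~\ref{lem:compare}).
\item A path that makes a linear displacement is in this situation at a positive density of times. The proof uses only a maximal inequality and a count of crossings (Lemmas~\ref{lem:good} and~\ref{lem:separating}).
\item If a linear displacement is not exponentially unlikely, we average along such paths and obtain a stationary process. Its velocity is determined by its past, while its future is absolutely continuous with respect to the original process. The original process therefore has this velocity with positive probability (Proposition~\ref{prop:velocity}).
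\item Any such velocity can be adopted, with probability bounded below, each time the process has a thin past behind a suitable hyperplane. Two distinct velocities can therefore coexist only if they point in opposite directions (Proposition~\ref{prop:adopt}).
\end{itemize}
Theorem~\ref{thm:sharp} is proved in Section~\ref{sec:sharp}, and the appendix contains an ergodic lemma.

Several ideas come from random walks in random environment. In that setting a law of large numbers with at most two opposite velocities follows from regeneration arguments \cite{SZ,Z,G}; see \cite{KZ} for excited walks. The use of stationary processes of transient increments goes back to Varadhan's work on large deviations \cite{V}, which Rassoul-Agha \cite{RA} extended to other non-Markovian lattice walks, including some reinforced ones. For uniformly elliptic lattice rules of finite range, our conclusions are close to what those methods give. What is new here is the treatment of unbounded interactions, of the polymer, and of memory that is only square summable. Square summability plays the same role in the uniqueness theorem of Johansson and \"Oberg for $g$-measures \cite{JO}. The example in Theorem~\ref{thm:sharp}(b) adapts the hierarchical majority rules of \cite{BK,BHS}.

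\section{Proofs of Theorems \ref{thm:LLN} and \ref{thm:zero}}\label{sec:main}

In this section Assumption~\ref{as:polymer} or Assumption~\ref{as:walk} holds, and $(\F_t)$ is the filtration of $X$. For the walk we condition only at integer times. We use $\P$ also for the law of $X$. If $\omega$ is a path on $[0,t]$, then $\P_\omega$ is the law of $(X_{t+s}-X_t)_{s\ge0}$ given $X|_{[0,t]}=\omega$. We fix a unit vector $e$ and put
\[
y_t:=\langle e,X_t\rangle,\qquad \sigma_k:=\inf\{t\ge0:y_t=k\}\quad\text{for }k\in\Z_+ .
\]
We will often use the following estimate, obtained by splitting the integral dyadically. If $\mu$ is a measure on $[0,\infty)$ with $\mu([0,r])\le Mr$ for all $r\ge1$, then
\begin{equation}\label{eq:dyadic}
\int(1+a+x)^{-q}\,\mu(\mathrm dx)\le C_qM(1+a)^{1-q}\quad\text{for }q>1,\ a\ge0 .
\end{equation}

\subsection{Forgetting the past}

Let $M\ge1$. We denote by $\cB_M$ the set of finite paths $\omega$, on any interval $[0,t]$, whose relative heights $g_u:=\langle e,\omega_u-\omega_t\rangle$ satisfy
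\[
g_u\le1\ \text{ for all }u\le t,\qquad |\{u\le t:g_u\ge-r\}|\le Mr\ \text{ for all }r\ge1 .
\]
For $n\in\N$, we denote by $\cC_M^n$ the set of infinite paths $\eta$ from the origin whose heights $h_s:=\langle e,\eta_s\rangle$ satisfy
\[
h_s\ge-M\ \text{ for all }s\le n,\qquad |\{s\le n:h_s\le r\}|\le Mr\ \text{ for all }r\ge1 .
\]
The sets $\cC_M^n$ decrease with $n$, and we let $\cC_M^\infty$ be their intersection. Both $\cB_M$ and $\cC_M^n$ increase with $M$.

\begin{lemma}\label{lem:compare}
For each $M$ there is a constant $\Gamma_M$ with the following property. If $\omega\in\cB_M$, $n\in\N\cup\{\infty\}$, and $A\subset\cC_M^n$ is an event determined by the path up to time $n$, then
\[
\P_\omega(A)\le\Gamma_M\P(A)^{1/2}\quad\text{and}\quad\P(A)\le\Gamma_M\P_\omega(A)^{1/2}.
\]
\end{lemma}

\begin{proof}
It suffices to treat finite $n$. Indeed, letting $n\to\infty$ then gives both inequalities for $A'\cap\cC_M^\infty$ whenever $A'$ depends on a bounded time interval, and the monotone class theorem extends them to all $A'$.

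Constants in this proof may depend on $M$, but not on $\omega$ or $n$. Let $Z$ be the density of $\P_\omega$ with respect to $\P$ for the path up to time $n$. We construct a positive random variable $\widetilde Z$ such that
\begin{equation}\label{eq:Ztilde}
\widetilde Z=Z\ \text{ on }\cC_M^n,\qquad \E\widetilde Z^2\le C,\qquad\E\widetilde Z^{-1}\le C .
\end{equation}
This is enough, because $\P_\omega(A)=\E[\one_A\widetilde Z]$ and the Cauchy--Schwarz inequality gives
\[
\P_\omega(A)^2\le\P(A)\,\E\widetilde Z^2,\qquad\P(A)^2\le\P_\omega(A)\,\E\widetilde Z^{-1}.
\]

\emph{The polymer.} Under $\P_\omega$ the path $\eta$ solves \eqref{eq:polymer} with the additional bounded drift $F(\eta_s)$, where
\[
F(x):=\int_0^tf(x+\omega_t-\omega_u)\rmd u .
\]
Suppose that $h:=\langle e,x\rangle\ge-M$. Since $g_u\le1$, we have $|h|+|g_u|\le|h-g_u|+2M+2$. Hence \eqref{eq:dyadic} yields
\[
\|F(x)\|\le C\int_0^t(1+|h|+|g_u|)^{-1-\beta}\rmd u\le C(1+|h|)^{-\beta}.
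\]
As $2\beta>1$, a second application of \eqref{eq:dyadic} gives a constant $\Gamma$ such that
\[
\int_0^n\|F(\eta_s)\|^2\rmd s\le\Gamma\quad\text{for all }\eta\in\cC_M^n .
\]
By Girsanov's theorem, $Z$ is the value at time $n$ of the stochastic exponential of $\int\langle F(\eta_s),\mathrm dB_s\rangle$. Let $\widetilde Z$ be the value at time $n$ of the same exponential, stopped when $\int\|F(\eta_s)\|^2\rmd s$ first exceeds $\Gamma$. Then \eqref{eq:Ztilde} holds with $C=\mathrm e^{\Gamma}$.

\emph{The walk.} Translate $\omega$ so that it ends at the origin. Let $R_j(u)$ be the ratio of the probability of the step $u$ after the concatenation of $\omega$ and $(\eta_0,\dots,\eta_j)$ to its probability after $(\eta_0,\dots,\eta_j)$ alone. Put $a_j:=\max_u|\log R_j(u)|$. Then $Z=\prod_{j<n}R_j(\eta_{j+1}-\eta_j)$.

Let $\eta\in\cC_M^n$. Since the interpolated paths have unit speed, for $r\ge1$ at most $3Mr$ integer times satisfy $g_u\ge-r$, and at most $3Mr$ integers $j\le n$ satisfy $h_j\le r$. As $h_j\ge-M$, the path $\omega$ is $M_1$-sparse at every $\eta_j$, for some $M_1$ depending only on $M$. Its distance from $\eta_j$ is at least $h_j-1$. So Assumption~\ref{as:walk}(ii) gives $a_j\le C_{M_1}(h_j-1)^{-\beta}$ when $h_j\ge\rho_{M_1}+1$. When $h_j<\rho_{M_1}+1$, both $(\eta_0,\dots,\eta_j)$ and its concatenation with $\omega$ are $M_2$-sparse at $\eta_j$, for some $M_2$ depending only on $M$. Then Assumption~\ref{as:walk}(i) gives $a_j\le\log(1/\eps_{M_2})$. In both cases $a_j\le C(1+|h_j|)^{-\beta}$. By \eqref{eq:dyadic}, there is a constant $\Gamma$ with $\sum_{j<n}a_j^2\le\Gamma$ on $\cC_M^n$.

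Let $\widetilde Z$ be the product of the factors $R=R_j(\eta_{j+1}-\eta_j)$ over those $j<n$ for which $a_0^2+\dots+a_j^2\le\Gamma$. This condition is $\F_j$-measurable. Each factor has conditional mean one under $\P$, so for such $j$
\[
\E[R^2\mid\F_j]=1+\E[(R-1)^2\mid\F_j]\le \mathrm e^{Ca_j^2},\qquad
\E[R^{-1}\mid\F_j]=1+\E[(R-1)^2/R\mid\F_j]\le \mathrm e^{Ca_j^2}.
\]
The partial products of $R^2\mathrm e^{-Ca_j^2}$ and of $R^{-1}\mathrm e^{-Ca_j^2}$ are therefore supermartingales, and \eqref{eq:Ztilde} follows.
\end{proof}

\subsection{Good levels and separating times}

Let $N\in\N$ and suppose that $\sigma_N<\infty$. A \emph{crossing} of $[k,k+1]$ is an interval $[s,t]\subset[0,\sigma_N]$ such that $\{y_s,y_t\}=\{k,k+1\}$ and $k<y<k+1$ on $(s,t)$. Distinct crossings, of the same interval or of different ones, have disjoint interiors. Given $M\ge1$ and $\theta>0$, we call an integer $k\in[0,N)$ a \emph{good level} if
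\begin{itemize}
\item[(G1)] $|\{t\le\sigma_N:|y_t-k|\le r\}|\le Mr$ for all $r\ge1$, and
\item[(G2)] every crossing of $[k,k+1]$ has length at least $\theta$.
\end{itemize}

\begin{lemma}\label{lem:good}
Let $K\in\N$ and $M:=140K$. There are $\theta\in(0,1]$, with $\theta=1$ for the walk, and events $\Omega_N$ with $\P(\Omega_N^c)\le C\mathrm e^{-cN}$, such that on $\Omega_N\cap\{\sigma_N\le KN\}$ there are at least $0.9N$ good levels.
\end{lemma}

\begin{proof}
Suppose that $\sigma_N\le KN$. For each $k\in[0,N)$ violating (G1), choose an interval $[k-r,k+r]$ with $r\ge1$ in which $y$ spends more than $Mr$ units of time before $\sigma_N$. By the Vitali covering lemma, these intervals have a disjoint subfamily whose threefold dilations cover all such $k$. A dilated interval contains at most $7r$ integers. Hence at most $7KN/M=N/20$ levels violate (G1). For the walk, (G2) always holds with $\theta=1$, and the proof is complete.

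For the polymer, let $k$ satisfy (G1), and let $t\le\sigma_N$ be such that $y_t\in[k,k+1]$. Then $1+\|X_t-X_u\|\ge\frac12(1+|y_u-k|)$, so \eqref{eq:dyadic} gives $\|b_t\|\le C_0M$ for a constant $C_0$ depending only on $f$. Take $\theta\le1/(2C_0M)$. Over any crossing of $[k,k+1]$ shorter than $\theta$, the Brownian motion $W:=\langle e,B\rangle$ must change by at least $1/2$.

Let $\tau_0:=0$ and $\tau_{j+1}:=\inf\{t>\tau_j:|W_t-W_{\tau_j}|=1/8\}$. An interval over which $W$ changes by at least $1/2$ contains some $[\tau_j,\tau_{j+1}]$. The number of levels satisfying (G1) but not (G2) is thus at most the number of $j$ with $\tau_{j+1}\le KN$ and $\tau_{j+1}-\tau_j<\theta$. The differences $\tau_{j+1}-\tau_j$ are i.i.d.\ with mean $1/64$. Decrease $\theta$ so that $\theta\le1$ and $128K\,\P(\tau_1<\theta)\le1/40$. Let $\Omega_N$ be the event that $\tau_{128KN}>KN$ and that at most $N/20$ of the first $128KN$ differences are smaller than $\theta$. By Chernoff's bound, $\P(\Omega_N^c)\le C\mathrm e^{-cN}$.
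\end{proof}

\begin{corollary}\label{cor:linear}
There is a constant $L$ such that $\limsup_{t\to\infty}\|X_t\|/t\le L$ almost surely.
\end{corollary}

\begin{proof}
Take $K=1$. Almost surely $\Omega_N$ occurs for all large $N$. Then either $\sigma_N>N$, or there are $0.9N$ good levels and (G2) gives $\sigma_N\ge0.9\,\theta N$. Apply this to the $2d$ signed coordinate directions.
\end{proof}

Let $k$ be a good level, and let $s_k$ be the last time before $\sigma_{k+1}$ at which $y=k$. By (G2) the interval $[s_k,\sigma_{k+1})$ contains a multiple of $\theta$, and we denote the first one by $t_k$. Different good levels give different times. We have $y_{t_k}\in[k,k+1)$ and $y\le k+1$ on $[0,t_k]$, so (G1) shows that
\begin{equation}\label{eq:pastgood}
X|_{[0,t_k]}\in\cB_M .
\end{equation}

We say that a time $t$ is \emph{$(M,n)$-separating} if $X|_{[0,t]}\in\cB_M$ and $X_{t+\cdot}-X_t\in\cC_M^n$. The next lemma is deterministic. Its point is that $M'$ does not depend on $n$.

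\begin{lemma}\label{lem:separating}
Fix $M\in\N$ and $\theta>0$. Let $N_j\to\infty$, and for each $j$ consider a continuous path from the origin with $\sigma_{N_j}<\infty$ and at least $0.9N_j$ good levels. After passing to a subsequence, there is an integer $M'$ with the following property. For every $n\in\N$ and all large $j$, the $j$th path has at least $N_j/2$ times in $\theta\Z\cap[0,\sigma_{N_j})$ that are $(M',n)$-separating.
\end{lemma}

\begin{proof}
We write $N=N_j$. For $l\ge1$, let $N\pi_j(l)$ be the number of good levels $k<N-l$ such that $y_t<k$ for some $t\in[\sigma_{k+l},\sigma_{k+l+1}]$. For each such pair $(k,l)$, this time interval contains a crossing of $[k,k+1]$. By (G1) with $r=1$ and (G2), a good level has at most $M/\theta$ crossings. Therefore $\sum_l\pi_j(l)\le M/\theta$.

Pass to a subsequence along which $\pi_j(l)\to\pi(l)$ for every $l$. By Fatou's lemma $\sum_l\pi(l)<\infty$, so we can fix $D\ge1$ with $\sum_{l\ge D}\pi(l)<0.05$. Given $n$, put $m:=\lceil2n/\theta\rceil$. Consider the integers $k\in[D,N-m)$ such that
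\begin{itemize}
\item[(a)] $k$ and $k-D$ are good;
\item[(b)] $y\ge k-D$ on $[\sigma_k,\sigma_{k+m+1}]$;
\item[(c)] at least half of the levels $k+1,\dots,k+m$ are good.
\end{itemize}
Condition (a) fails for at most $0.2N$ values of $k$. Among the others, (b) fails for at most $N\sum_{l=D}^{D+m}\pi_j(l)$ values, and this is at most $0.05N$ for large $j$. By Markov's inequality, (c) fails for at most $0.2N$ values. So for large $j$ all three conditions hold for at least $N/2$ values of $k$.

For such a $k$, conditions (c) and (G2) give $\sigma_{k+m+1}\ge\sigma_{k+1}+\theta m/2\ge t_k+n$. By (b), we have $y_{t_k+s}-y_{t_k}\ge-D-1$ for $s\le n$. If moreover $y_{t_k+s}-y_{t_k}\le r$, then $|y_{t_k+s}-k|\le D+r+1$. By (G1), the set of such $s$ has measure at most $M(D+2)r$ for $r\ge1$. Together with \eqref{eq:pastgood}, this shows that $t_k$ is $(M',n)$-separating with $M':=M(D+2)$.
\end{proof}

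\subsection{From a linear displacement to a velocity}

\begin{proposition}\label{prop:velocity}
Suppose that, for some $K\in\N$,
\begin{equation}\label{eq:subexp}
\limsup_{N\to\infty}\frac1N\log\P(\sigma_N\le KN)=0 .
\end{equation}
Then there is $v\in\cV$ with $\langle e,v\rangle>0$.
\end{proposition}

\begin{proof}
Take $M$, $\theta$ and $\Omega_N$ from Lemma~\ref{lem:good}, and let $I_N:=\lceil KN/\theta\rceil$. Let $E$ be the Polish space of continuous paths on $[0,\theta]$ starting at the origin. We embed $E$ homeomorphically, as a Borel subset, in a compact metric space $\widehat E$, for instance the Hilbert cube. We identify $X$ with the sequence of its pieces
\[
\zeta_i:=(X_{i\theta+s}-X_{i\theta})_{0\le s\le\theta}\in E,\qquad i\ge0 .
\]
In this way $\P$ becomes a Borel measure on $\widehat E^{\Z_+}$. Fix a countable base of this space consisting of open cylinders, and let $\mathcal U$ be the family of its finite unions.

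\smallskip
\emph{Step 1: selection of typical paths.}
For each $m$, fix a countable dense family of continuous functions $\widehat E^m\to[0,1]$. A \emph{test} consists of a function $\varphi$ from one of these families, a set $U\in\mathcal U$, and positive integers $M'$ and $n$, where $n$ is so large that $U$ is determined by the path up to time $n$. There are countably many tests, and we enumerate them. Given a test, let $\chi_i^n$ be the indicator that $i\theta$ is $(M',n)$-separating, and put, for $i\ge m$,
\[
\Delta_i:=\varphi(\zeta_{i-m},\dots,\zeta_{i-1})\Bigl(\chi_i^n\,\one_U(\zeta_i,\zeta_{i+1},\dots)-\Gamma_{M'}\P(U\cap\cC_{M'}^n)^{1/2}\Bigr).
\]
The variables $\Delta_i$ are uniformly bounded and $\F_{i\theta+n}$-measurable. By Lemma~\ref{lem:compare}, $\E[\Delta_i\mid\F_{i\theta}]\le0$. Split the indices into residue classes modulo $\lceil n/\theta\rceil$ and apply Azuma's inequality in each class. For every $\eps>0$ we obtain
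\[
\P\Bigl(\sum_{m\le i<I_N}\Delta_i>\eps I_N\Bigr)\le C\mathrm e^{-cN},
\]
with constants depending on the test and on $\eps$.

By \eqref{eq:subexp}, finitely many exponentially unlikely events cannot cover $\{\sigma_N\le KN\}$ for all large $N$. So for each $j$ we can choose $N_j\ge j$ and one path in $\Omega_{N_j}\cap\{\sigma_{N_j}\le KN_j\}$ such that
\begin{equation}\label{eq:tests}
\frac1{I_{N_j}}\sum_{m\le i<I_{N_j}}\Delta_i\le\frac1j\quad\text{for each of the first $j$ tests.}
\end{equation}
We apply Lemma~\ref{lem:separating} to these paths. From now on $M'$ is the integer given by that lemma, and $j$ runs along the corresponding subsequence.

\smallskip
\emph{Step 2: a stationary limit.}
To the $j$th path we associate the sequence $(\zeta_i,(\chi_i^n)_{n\in\N})_{i\ge0}$, extended arbitrarily to $i<0$. It is a point of the compact space $(\widehat E\times\{0,1\}^\N)^\Z$. Take the empirical measure of its first $I_{N_j}$ shifts, and let $\Q$ be a weak limit point of these measures as $j\to\infty$. Then $\Q$ is shift-invariant. Lemma~\ref{lem:separating} gives $\Q(\chi_0^n=1)\ge\theta/(2K)$ for all $n$. Since $\chi_0^n$ is nonincreasing in $n$, the event
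\[
\mathcal S:=\{\chi_0^n=1\text{ for all }n\}
\]
satisfies $\Q(\mathcal S)\ge\theta/(2K)>0$.

\smallskip
\emph{Step 3: absolute continuity.}
Write $\zeta^+:=(\zeta_i)_{i\ge0}$ and $\mathcal P:=\sigma(\zeta_i:i<0)$, and abbreviate $\varphi:=\varphi(\zeta_{-m},\dots,\zeta_{-1})$. The function $\varphi\,\chi_0^n\one_U(\zeta^+)$ is lower semicontinuous. Hence \eqref{eq:tests} and the portmanteau theorem give
\[
\E_\Q\bigl[\varphi\,\chi_0^n\one_U(\zeta^+)\bigr]\le\Gamma_{M'}\P(U\cap\cC_{M'}^n)^{1/2}\,\E_\Q\varphi
\]
for all large $n$. Let $n\to\infty$, and let $\nu$ be a regular version of the random measure $A\mapsto\Q(\mathcal S\cap\{\zeta^+\in A\}\mid\mathcal P)$. Since $\varphi$ ranges over dense families, we find that $\Q$-almost surely
\begin{equation}\label{eq:ac}
\nu(A)\le\Gamma_{M'}\P(A\cap\cC_{M'}^\infty)^{1/2}
\end{equation}
simultaneously for all $A\in\mathcal U$. Every open set is an increasing union of members of $\mathcal U$, so \eqref{eq:ac} holds for all open sets. By outer regularity of the finite measure $\P(\,\cdot\cap\cC_{M'}^\infty)$, it holds for all Borel sets.

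\smallskip
\emph{Step 4: the velocity.}
When $\zeta_i\in E$ for all $i\ge0$, let $Y$ be the path obtained by concatenating these pieces. Let $\mathcal A$ be the event that $\zeta_i\in E$ for all $i\in\Z$ and $\limsup_{t\to\infty}\|Y_t\|/t\le L$. This event is shift-invariant. By \eqref{eq:ac} and Corollary~\ref{cor:linear}, almost surely on $\mathcal S$ the pieces with $i\ge0$ lie in $E$ and the bound on $Y$ holds. By Poincar\'e's recurrence theorem, almost every point of $\mathcal S$ has arbitrarily negative shifts in $\mathcal S$, so the pieces with $i<0$ lie in $E$ as well. Thus $\mathcal S\subset\mathcal A$ up to a null set.

Lemma~\ref{lem:ergodic}, applied under $\Q(\,\cdot\mid\mathcal A)$, shows that $Y_t/t$ converges almost surely on $\mathcal A$. Call the limit $V$, and set $V:=0$ off $\mathcal A$. Then $V$ is a shift-invariant function of $(\zeta_i)_{i\in\Z}$. Approximating it in probability by functions of finitely many pieces, and shifting these pieces to negative indices, we see that $V$ agrees almost surely with a $\mathcal P$-measurable variable. Consequently
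\[
\nu\bigl(\{\eta:\eta_t/t\to V\}\bigr)=\Q(\mathcal S\mid\mathcal P)\quad\text{almost surely,}
\]
and the right side is positive with positive probability. Choose a realization for which it is positive and \eqref{eq:ac} holds, and let $v$ be the value of $V$ there. Then
\[
\P\bigl(X_t/t\to v,\ X\in\cC_{M'}^\infty\bigr)>0 .
\]
A path in $\cC_{M'}^\infty$ spends at most $M'r$ units of time below height $r$, for every $r\ge1$. Hence $\langle e,v\rangle\ge1/M'$, and $v\in\cV$.
\end{proof}

\subsection{Uniqueness of the velocity in a half-space}

\begin{proposition}\label{prop:adopt}
Let $v\in\cV$ satisfy $\langle e,v\rangle>0$. Then $X_t/t\to v$ almost surely on the event $\{\limsup_{t\to\infty}y_t/t>0\}$.
\end{proposition}

\begin{proof}
This event is contained in the union over $K\in\N$ of the events
\[
H_K:=\{\sigma_N\le KN\text{ for infinitely many }N\}.
\]
Fix $K$, and take $M$ and $\theta$ from Lemma~\ref{lem:good}. By that lemma, the Borel--Cantelli lemma and \eqref{eq:pastgood}, almost surely on $H_K$ there are infinitely many $t\in\theta\Z$ with $X|_{[0,t]}\in\cB_M$.

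Every continuous path from the origin with velocity $v$ belongs to $\cC_{M'}^\infty$ for some $M'$, because $\langle e,v\rangle>0$. So there is $M'\ge M$ for which $A:=\{\eta:\eta_t/t\to v\}\cap\cC_{M'}^\infty$ has $\P(A)>0$. At each of the times just found, Lemma~\ref{lem:compare} gives
\[
\P(X_s/s\to v\mid\F_t)\ge\P_{X|_{[0,t]}}(A)\ge\P(A)^2/\Gamma_{M'}^2>0 .
\]
By L\'evy's zero--one law, the left side converges almost surely to the indicator of $\{X_s/s\to v\}$ as $t\to\infty$ in $\theta\Z$. This indicator is therefore equal to one almost surely on $H_K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:LLN}]
(a) Let $e$ be one of the $2d$ signed coordinate vectors, and suppose that $\{\limsup y_t/t>0\}$ has positive probability. By the Borel--Cantelli lemma, $\sum_N\P(\sigma_N\le KN)=\infty$ for some $K$, so \eqref{eq:subexp} holds. By Propositions~\ref{prop:velocity} and~\ref{prop:adopt}, $X_t/t$ converges to an element of $\cV$ almost surely on this event. If none of these $2d$ events occurs, then $X_t/t\to0$.

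(b) Suppose that $v,v'\in\cV$ do not point in opposite directions. The unit vector $e$ proportional to $v/\|v\|+v'/\|v'\|$ has a positive scalar product with both. By Proposition~\ref{prop:adopt}, $X_t/t\to v$ almost surely on the event $\{X_t/t\to v'\}$, which has positive probability. Hence $v=v'$. Since three vectors cannot point in pairwise opposite directions, $\cV$ has at most two elements.

(c) By Proposition~\ref{prop:velocity}, the probability $\P(\sigma_N\le KN)$ decays exponentially in $N$ for every $K$. For large $t$, the event in the statement is contained in $\{\sigma_N\le KN\}$ with $N=\lfloor\eps t\rfloor$ and $K=\lceil2/\eps\rceil$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zero}]
For each $R\in G$ the processes $RX$ and $X$ have the same law, so $R\cV=\cV$. If $\cV$ were nonempty, Theorem~\ref{thm:LLN}(b) would show that it spans a line invariant under $G$. Hence $\cV$ is empty. The two conclusions follow from Theorem~\ref{thm:LLN}(a), and from Theorem~\ref{thm:LLN}(c) applied to the signed coordinate vectors.
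\end{proof}

\section{Proof of Theorem \ref{thm:sharp}}\label{sec:sharp}

\subsection{Dimension one}

Consider the two edges at the current position. If exactly one of them has been traversed an odd number of times, let the walk take the other with probability $2/3$. Otherwise let it make a fair step. This rule has finite range and is invariant under reflection. At a site $x\ne0$ the edge with an odd count is the one leading towards the origin, and at the origin both counts are even. So $S$ is the Markov chain with drift $\frac13\operatorname{sgn}(x)$. It has velocity $1/3$ or $-1/3$, each with probability $1/2$. This proves part (a).

\subsection{Below the critical exponent}

Fix $d\ge2$ and $0<\beta<1/2$. Choose an even integer $\Lambda\ge4$ with $\Lambda^{1-2\beta}\ge4d$, and put
\[
L_k:=\Lambda^k,\qquad\delta_k:=\tfrac12L_k^{-\beta},\qquad p_k:=(1-1/d)\,d^{-k}.
\]
An integer $k_0\ge1$ will be chosen below. The $j$th step of the walk is $\xi_je_{a_j}$, where $e_1,\dots,e_d$ are the coordinate vectors and $\xi_j=\pm1$. The axis $a_j$ is uniform on $\{1,\dots,d\}$ and independent of the past. The \emph{rank} $r_j$ of the step is the largest $k\le j$ such that $a_{j-k+1}=\dots=a_j$. Thus $\P(a_j=1,r_j=k)=p_k$ for $j>k$. Define
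\[
m_k^a(j):=\operatorname{sgn}\sum_{j-L_k\le i<j}\xi_i\one_{\{a_i=a,\,r_i=k\}}\quad\text{for }j>L_k,
\]
with $\operatorname{sgn}0=0$, and put $m_k^a(j):=0$ for $j\le L_k$. Given the past and given $a_j=a$ and $r_j=k$, the sign $\xi_j$ has mean $\delta_km_{k+1}^a(j)$ if $k\ge k_0$, and mean zero otherwise. In words, steps of rank $k$ are slightly biased towards the recent majority among steps of rank $k+1$ along the same axis.

This rule is invariant under signed permutations and satisfies $p\ge1/(4d)$, so condition (i) of Assumption~\ref{as:walk} holds. To check condition (ii), delete an initial segment at distance at least $\rho$ from the endpoint. At least $\rho$ steps remain. Fix the axis of the next step. If the deletion changes its rank, then both ranks are at least $\rho$, and both biases are at most $C\rho^{-\beta}$ in absolute value. If the rank is unchanged and equal to $k$, then the bias is unchanged unless $\rho<L_{k+1}+k+1$. In that case both biases are at most $\delta_k\le C\rho^{-\beta}$ in absolute value. This proves condition (ii).

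It remains to exhibit a linear displacement. We write $m_k:=m_k^1$ and let $K\to\infty$.

\smallskip
\emph{Step 1: the top rank.}
Up to time $2L_K<L_{K+1}$, the steps of rank at least $K$ are unbiased. Given the axes, their signs are independent and fair. Let
\[
E_K:=\{m_K(j)=1\text{ for all }L_K<j\le2L_K\}.
\]
The events $\{a_i=1,r_i=K\}$ are $(K+1)$-dependent, and $p_KL_K/K\to\infty$. By Chebyshev's inequality and monotonicity, the number of them occurring up to time $uL_K$, divided by $p_KL_K$, converges to $u$ in probability, uniformly in $u\in[0,2]$. Donsker's theorem therefore gives
\[
\liminf_{K\to\infty}\P(E_K)\ge c_0:=\P\Bigl(\min_{1\le u\le2}(W_u-W_{u-1})>0\Bigr)>0,
\]
where $W$ is a one-dimensional Brownian motion.

\smallskip
\emph{Step 2: the majority is passed down.}
For $k_0\le k\le K$, let $T_k:=L_k+\dots+L_K\le\frac43L_K$ and
\[
q_k:=\max_{T_k<j\le2L_K}\P\bigl(E_K\cap\{m_k(j)\ne1\}\bigr).
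\]
Then $q_K=0$. Let $k<K$ and $T_k<j\le2L_K$. Every $i$ in the window $[j-L_k,j)$ exceeds $T_{k+1}$. So, outside a subset of $E_K$ of probability at most $L_kq_{k+1}$, we have $m_{k+1}(i)=1$ throughout the window.

Let $n$ be the number of steps in the window with axis $1$ and rank $k$. Cut the window into blocks of length $k+1$. Independently, each block ends with such a step with probability $p_k$. By Chernoff's bound, $n\ge n_k:=\frac12p_k\lfloor L_k/(k+1)\rfloor$ except with probability $\mathrm e^{-n_k/4}$.

When $m_{k+1}=1$ throughout the window, the sum defining $m_k(j)$ equals $\delta_kn$ plus the sum of the $n$ centered signs. Given the axes, the centered signs are martingale differences bounded by $2$. By Azuma's inequality, their sum is at most $-\delta_kn$ with conditional probability at most $\exp(-\delta_k^2n/8)$. Our choice of $\Lambda$ gives $\delta_k^2n_k\ge c2^k$. Therefore
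\[
q_k\le L_kq_{k+1}+2\mathrm e^{-c2^k},\qquad\text{and hence}\qquad q_k\le\bar q_k:=2\sum_{l\ge k}\Lambda^{l^2}\mathrm e^{-c2^l},
\]
where $c>0$ depends on neither $K$ nor $k_0$. We now fix $k_0$ so large that $\sum_{k>k_0}\bar q_k\le c_0p_{k_0}/8$.

\smallskip
\emph{Step 3: the displacement.}
Let $J$ be the set of integers in $(\frac32L_K,2L_K]$, so that $\#J=L_K/2$. Let $n_0$ be the number of $j\in J$ with $a_j=1$ and $r_j=k_0$. Let $n_1$ be the number of pairs $(j,k)$ with $j\in J$, $k_0<k\le K$ and $m_k(j)\ne1$. The increment of the first coordinate of $S$ over $J$ is the sum of two terms. One is a martingale increment of variance at most $\#J$. The other is the sum of the biases of the steps with axis $1$, which is at least $\delta_{k_0}(n_0-2n_1)$.

We have $n_0/\#J\to p_{k_0}$ in probability. By Step 2, $\E[n_1\one_{E_K}]\le c_0p_{k_0}\#J/8$, so
\[
\P\bigl(E_K\cap\{n_1>p_{k_0}\#J/4\}\bigr)\le c_0/2 .
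\]
Together with Step 1, this gives
\[
\liminf_{K\to\infty}\P\Bigl(\langle e_1,S_{2L_K}-S_{3L_K/2}\rangle\ge\tfrac16\delta_{k_0}p_{k_0}L_K\Bigr)\ge\frac{c_0}2 .
\]
Thus $S_n/n$ does not converge to $0$ in probability, and part (b) is proved. \qed

\appendix
\section{An ergodic theorem without integrability}

The following fact is of a classical type; compare Tanny \cite{Ta}. We include a proof, since the pieces in Proposition~\ref{prop:velocity} are not known to be integrable.

\begin{lemma}\label{lem:ergodic}
Let $Y$ be a continuous path in $\R^d$ with $Y_0=0$ whose pieces $(Y_{i\theta+s}-Y_{i\theta})_{0\le s\le\theta}$, $i\ge0$, form a stationary sequence. If $\limsup_{t\to\infty}\|Y_t\|/t\le L$ almost surely for a constant $L$, then $Y_t/t$ converges almost surely.
\end{lemma}

\begin{proof}
Let $Z$ be a coordinate of $Y$, and put
\[
G_i:=\sup_{s\ge0}\bigl(Z_{i\theta+s}-Z_{i\theta}-(L+1)s\bigr),\qquad H_i:=Z_{(i+1)\theta}-Z_{i\theta}+G_{i+1}-G_i .
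\]
Both sequences are stationary, $0\le G_i<\infty$, and $H_i\le(L+1)\theta$. By Birkhoff's theorem for variables bounded above,
\[
\frac{Z_{j\theta}+G_j}{j\theta}=\frac{G_0+H_0+\dots+H_{j-1}}{j\theta}
\]
converges almost surely to a random limit $a\in[-\infty,\infty)$. For $t\in[j\theta,(j+1)\theta]$ we have $Z_t\le Z_{j\theta}+G_j+(L+1)\theta$, so $\limsup Z_t/t\le a$ almost surely. By stationarity $G_j/j\to0$ in probability, so $Z_{j\theta}/(j\theta)\to a$ in probability.

The same argument for $-Z$ produces a limit $a'\in[-\infty,\infty)$ with $\liminf Z_t/t\ge-a'$ almost surely and $Z_{j\theta}/(j\theta)\to-a'$ in probability. Hence $a=-a'$ is finite, and $Z_t/t\to a$ almost surely.
\end{proof}

\end{document}
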